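\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{mainthm}{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem*{remarks}{Remarks}
\newtheorem*{notation}{Notation}
\newtheorem{convention}[equation]{Convention}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}

\title{The Kerner--N\'emethi inequality in codimension two}
\author{Claude}
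\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Milnor number and the geometric genus of an isolated complete intersection singularity of dimension $n\geq3$ and of codimension two satisfy
$\mu>\frac{(n+1)\,(n+2)!}{2^{n+2}-2}\,p_g$.
The constant is optimal. This is the codimension-two case of the conjecture by which Kerner and N\'emethi corrected that of Durfee. The proof compares two filtrations on the Frobenius thickening of the singularity in large characteristic~$p$. Poles of order less than $p$ are controlled by a logarithmic $D$-module, and a Minkowski inequality for colengths carries the resulting estimate to the poles of higher order.
\end{abstract}

\maketitle

\section*{Introduction}

Let $(X,0)\subset(\CC^{n+r},0)$ be an isolated complete intersection singularity of dimension $n\geq2$. Its \emph{Milnor number} $\mu$ is the middle Betti number of a smoothing, and its \emph{geometric genus} $p_g$ is the dimension of $(R^{n-1}\pi_*\cO_Y)_0$ for a resolution $\pi:Y\to X$. Durfee \cite{Dur78} conjectured that $6p_g\leq\mu$ if $n=2$, and K.\,Saito \cite{Sai83} asked whether $(n+1)!\,p_g<\mu$ if $r=1$. The latter inequality was obtained for weighted homogeneous hypersurfaces in \cite{YZ06}. For arbitrary hypersurfaces of dimension $n\geq3$, a proof has recently been proposed by Du (cf.\ the account in \cite[\S1.2]{LYZ26}, also for the case of surfaces), and a sharper inequality is proved by Liu, Yau and Zhang \cite{LYZ26}.

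The constant $(n+1)!$ is too large as soon as $r\geq2$. This was discovered by Kerner and N\'emethi \cite{KN12,KN13}, who conjectured instead that, for $n\geq3$,
\[
C_{n,r}\,p_g\leq\mu,\qquad
C_{n,r}:=\binom{n+r-1}{n}\Bigl(\sum_{k_1+\cdots+k_r=n}\ \prod_{i=1}^r\frac1{(k_i+1)!}\Bigr)^{-1}.
\]
They proved this for homogeneous singularities \cite{KN13}, and for Newton non-degenerate ones with a sufficiently large Newton diagram \cite{KN17}. We know of no pair $(n,r)$ with $r\geq2$ for which the inequality has been established for all singularities. Our aim is to establish it for $r=2$ and every $n\geq3$.

\subsubsection*{The main theorems}

\begin{mainthm}\label{th:main}
Let $(X,0)$ be an isolated complete intersection singularity of dimension $n\geq3$ and of embedding dimension $n+2$. Then
\[
C_{n,2}\,p_g<\mu,\qquad\text{where}\quad C_{n,2}=\frac{(n+1)\,(n+2)!}{2^{n+2}-2}.
\]
\end{mainthm}

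For example, $16p_g<\mu$ for threefolds in $\CC^5$. We deduce Theorem \ref{th:main} from an inequality involving linear sections. Let $\mu^{(j)}$ be the Milnor number of a general $j$-dimensional linear section of $(X,0)$, so that $\mu^{(n)}=\mu$ and $\mu^{(0)}+1$ is the multiplicity. We set $\mu^{(-1)}=1$ and
\[
h_j=\mu^{(j)}+\mu^{(j-1)},\qquad v_j=\frac{h_j}{j+1}\quad(0\leq j\leq n),\qquad \eps=\frac{v_{n-2}}{v_{n-1}}.
\]
We also set $\kappa=(n+1)/2$ and, for $c\geq1$,
\[
\gamma(c)=\int_0^1\!\!\int_0^{c-u}u\,(u-\eps t)_+^{n-1}\,dt\,du,\qquad
G_n(\eps)=\int_1^22\lambda^{n-1}\gamma(\kappa+1-\lambda)\,d\lambda .
\]

\begin{mainthm}\label{th:refined}
With the assumptions of Theorem \ref{th:main}, we have
\[
p_g\leq\frac{h_n}{C_{n,2}}-\frac{h_{n-1}}{n!}\,G_n(\eps).
\]
\end{mainthm}

\begin{remarks}\leavevmode
\begin{enumerate}
\item (Optimality) For the cone over a smooth intersection of two hypersurfaces of degree $d$, the ratio $\mu/p_g$ tends to $C_{n,2}$ when $d\to\infty$ (cf.\ \cite[\S2]{KN13}).
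\item (Smaller embedding dimension) If a singular complete intersection in $\CC^{n+2}$ has embedding dimension $n+1$, then $C_{n,2}\,p_g\leq(n+1)!\,p_g<\mu$ by \cite[Th.\,1 and \S1.2]{LYZ26}. We do not use this result in the proofs.
\item (Higher codimension) We do not prove the conjecture for $r\geq3$. The place where our argument stops is indicated in Section \ref{subsec:open}.
\end{enumerate}
\end{remarks}

\subsubsection*{Idea of the proof}
Let $f_1,f_2$ be equations of $X$, reduced modulo a large prime $p$. The ring $\cO/(f_1^p,f_2^p)$ is a module of poles along $X$, with orders ranging from $0$ to $2p-2$. It contains a submodule of colength at least about $p^{n+2}p_g$, and we bound $p_g$ by producing elements of this submodule. The derivatives of $(f_1f_2)^{p-1}$ lead to $C_{n,2}\,p_g\leq\mu+\mu^{(n-1)}$, and the whole difficulty is to remove the term $\mu^{(n-1)}$. Further elements come from sections, with poles along the exceptional divisor, of a logarithmic $D$-module on the blow-up of the origin (Section \ref{sec:log}). We can count them only when the pole order along $X$ is less than $p$. For a hypersurface there are no other orders, while in codimension two the other orders carry most of the colength. We reach them by differentiating the elements already found, and we count the result by a Minkowski inequality (Section \ref{sec:mink}).

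For hypersurfaces, the count of Frobenius coefficients on the first blow-up and the use of logarithmic operators of order less than $p$ already occur in the work of Du and in \cite{LYZ26}. Lemma \ref{lem:U} and Section \ref{subsec:lattice} are variants of these ideas. The Minkowski inequality for multiplicities goes back to Teissier and Rees--Sharp. Our version relies on the value semigroups of \cite{KK14,Cut14} and on an inequality for radial functions which is familiar in convex geometry (cf.\ \cite{MR14}).

\begin{notation}
We set $N=n+2$ and $x_+=\max(x,0)$. We denote by $S$ the polynomial ring in $z_1,\dots,z_N$ over the ground field, by $\partial_i$ the partial derivatives, and by $\mm$ the ideal of the origin in $S$ or in a quotient of $S$. For a ring $R$, we denote by $R[y]_k$ the module of forms of degree $k$ in two variables $y=(y_1,y_2)$. The colength of a submodule $Q$ is denoted by $\col(Q)$. If $\dim R=d\geq1$ and $Q$ is a submodule of a free $R$-module of rank $\rho$, we set
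\[
\|Q\|=\bigl(d!\,\col(Q)/\rho\bigr)^{1/d}.
\]
\end{notation}

\section{A review of the numerical invariants}\label{sec:review}

By finite determinacy and Bertini's theorem, we can assume the following:
\begin{equation}\label{eq:setting}
\parbox{.85\textwidth}{$f_1,f_2\in\mm^2$ are polynomials, $X\subset\Aff^N$ is their zero scheme, and $df_1\wedge df_2$ vanishes nowhere on $X\smallsetminus\{0\}$.}
\end{equation}
Up to the end of Section \ref{sec:log} we allow any $n\geq2$. The ring $R=S/(f_1,f_2)$ is normal and Cohen--Macaulay. The linear coordinates are always chosen to be general. We set $R^{(j)}=R/(z_1,\dots,z_{n-j})$ and $R'=R^{(n-1)}$. The corresponding sections of $X$ of dimension $j\geq2$ satisfy \eqref{eq:setting} again.

\subsection{The Jacobian module}
Let us set $\xi_i=y_1\partial_if_1+y_2\partial_if_2\in R[y]_1$, and let $M^k\subset R[y]_k$ be the submodule generated by the products of $k$ of the $\xi_i$. By \eqref{eq:setting}, there exists $L_0$ such that $M^k\supset\mm^{L_0k}R[y]_k$ for all $k$. The next lemma is well known (cf.\ \cite{Gaf96}).

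\begin{lemma}\label{lem:BR}
For $0\leq j\leq n$ we have $\col(M^kR^{(j)})=v_j\,k^{j+1}/j!+O(k^j)$. Moreover, $v_1\geq v_0\geq2$.
\end{lemma}

\begin{proof}
The first assertion says that $MR^{(j)}$ has Buchsbaum--Rim multiplicity $h_j$. The fibre of $\bigoplus M^k$ at the origin has dimension at most $N-1$, so $\xi_2,\dots,\xi_N$ generate a reduction $M_0$ of $M$ there. By \cite{BR64}, the multiplicity of $M_0$ is the colength at the origin of the ideal of its $2\times2$ minors, which is $\mu^{(n)}+\mu^{(n-1)}$ by the L\^e--Greuel formula (cf.\ \cite[Chap.\,5]{Loo84}). Now $M_0R'$ is both a reduction of $MR'$ and the Jacobian module of $R'$, so we can continue down to $j=1$. The case $j=0$ is clear, since the local ring of $R^{(0)}$ at the origin has length $h_0\geq2$. Lastly, $h_1$ is the colength of an element of $\mm^2$ on a reduced curve of multiplicity $h_0$, hence $h_1\geq2h_0$.
\end{proof}

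\subsection{The adjoint ideals}
Let $\pi:Y\to X$ be a resolution which is an isomorphism away from the origin and such that $\mm\cO_Y=\cO_Y(-D)$. We use the generator $\omega=\operatorname{Res}(dz/f_1f_2)$ of $\omega_X$ to define the ideals
\[
J_t=\{g\in R\mid g\omega\in\Gamma(Y,\omega_Y(-tD))\}\qquad(t\in\ZZ).
\]
By duality and Grauert--Riemenschneider vanishing, $\col(J_0)=p_g$. We fix $t_0$ such that $J_{-t_0}=R$. The general linear form $z_1$ has the same order as $D$ along each exceptional component, hence
\begin{equation}\label{eq:J}
\mm J_t\subset J_{t+1}\qquad\text{and}\qquad(J_{t+1}:z_1)=J_t .
\end{equation}
In particular, $z_1$ embeds $J_{t-1}/J_t$ into $J_t/J_{t+1}$, so that $t\mapsto\col(J_t)$ is convex.

\subsection{Reduction to positive characteristic}
We choose a finitely generated subring $A\subset\CC$ over which $X$, its linear sections, their resolutions and the finitely many other data used below are defined. A \emph{reduction} is the base change by a homomorphism $A\to\kk=\overline{\mathbb F}_p$. We keep the same notation for reduced objects.

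\begin{convention}\label{conv:o}
A property holds for \emph{almost all reductions} if it holds for all of them after inverting one nonzero element of $A$. In particular, we can assume that $p$ is large. A quantity is $o(p^i)$ if, for every $\delta>0$, its absolute value is at most $\delta p^i$ for almost all reductions. Constants in $O(\cdot)$ do not depend on the reduction. Both kinds of estimates are uniform with respect to the ideals, modules and indices which vary in the statement.
\end{convention}

For almost all reductions, $\pi$ is a resolution, \eqref{eq:J} holds, $J_{-t_0}=R$, and the colengths of $J_0$ and $J_1$ are unchanged. So are the colengths of all the $\mm^k$ and of all the $M^kR^{(j)}$, by generic freeness in the form of \cite[Lem.\,8.1]{HR74}: the quotient of a finitely generated $A$-algebra by a finitely generated subalgebra becomes $A$-free after inverting one element.

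\section{A Minkowski inequality for colengths}\label{sec:mink}

\subsection{The case of ideals}
In this section $R$ is the ring of any singularity satisfying \eqref{eq:setting}, we denote its dimension by $d\geq2$, and we fix an integer $L\geq1$. The ideals below are arbitrary ideals of a reduction, and need not come from characteristic zero.

\begin{proposition}\label{prop:mink}
For ideals $I,I'$ containing $\mm^{Lp}$ in a reduction of $R$, we have
\[
\col(II')^{1/d}\leq\col(I)^{1/d}+\col(I')^{1/d}+o(p).
\]
\end{proposition}

\begin{proof}
Let us choose local coordinates $x_1,\dots,x_d$ at a point of the resolution lying above the origin, all defined over $A$. We order $\NN^d$ by total degree and then lexicographically, and we denote by $\nu(g)$ the least exponent in the Taylor expansion of $g\in R$, when this expansion is nonzero. This makes sense over $\CC$ and in each reduction, and $\nu$ is additive on products. For a vector subspace $V\subset R$, the number of elements of $\nu(V)$ of degree less than $j$ is the dimension $\rk_jV$ of the image of $V$ modulo $(x)^j$.

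Over $\CC$, the semigroup $\nu(R)$ generates the group $\ZZ^d$, since the resolution is birational. Let $\Sigma$ be the closed convex cone that it spans, and let $\Sigma_{<j}$ be the part of degree less than $j$. We will use two facts.
\begin{enumerate}
\item[(a)] By Izumi's theorem \cite{Izu85} for the normal germ $(X,0)$, there exists an integer $C$ such that, over $\CC$, any element whose expansion belongs to $(x)^{Cl}$ belongs to $\mm^l$.
\item[(b)] If $Z$ is a compact subset of the interior of $\Sigma$, then $pZ\cap\ZZ^d\subset\nu(R)$ in almost all reductions. Indeed, $Z$ is interior to the cone of a finitely generated subsemigroup which generates $\ZZ^d$ as a group. By Khovanskii's theorem (cf.\ \cite[\S1]{KK12}), this subsemigroup contains all lattice points of a translate of its cone. Its generators are values of finitely many elements defined over $A$, whose leading coefficients can be inverted.
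\end{enumerate}

\emph{Colengths as numbers of lattice points.} Let us set $\mathfrak b=\mm^{2Lp}$ and $j=2CLp$, and let $\mathfrak q$ be the ideal of elements whose expansion belongs to $(x)^j$. The numbers $\rk_jR$ and $\rk_j\mathfrak b$ are ranks of matrices with entries in $A$, so they cannot increase under reduction. Together with (b), this shows that in degree less than $j$ the reduced semigroup $\nu(R)$ differs from $\Sigma\cap\ZZ^d$ by $o(p^d)$ elements, and that $\rk_jR$ drops only by $o(p^d)$. Hence
\[
\col(\mathfrak b+\mathfrak q)=\rk_jR-\rk_j\mathfrak b
\]
drops at most by $o(p^d)$. Over $\CC$ it is equal to $\col(\mathfrak b)$ by (a), and $\col(\mathfrak b)$ is unchanged by reduction. Thus $(\mathfrak b+\mathfrak q)/\mathfrak b$ has dimension $o(p^d)$ in the reduction. For every ideal $I\supset\mathfrak b$ we obtain
\[
\col(I)=\col(I+\mathfrak q)+o(p^d)=\#\bigl((\Sigma_{<j}\cap\ZZ^d)\smallsetminus\nu(I)\bigr)+o(p^d).
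\]

\emph{Colengths as volumes.} Let us set $W_I=(\nu(I)\cap\Sigma)+\Sigma$, and let us fix $w$ interior to $\Sigma$ and $\delta>0$. By (b), for almost all reductions every lattice point of $(W_I+\delta pw)\cap\Sigma_{<j}$ belongs to $\nu(I)$. On the other hand, if $W$ is any set stable by addition of $\Sigma$, then $W\smallsetminus(W+sw)$ meets each line $x+\mathbb Rw$ in an interval of parameter length at most $s$, so it has volume $O(sp^{d-1})$ in a ball of radius $O(p)$. With $s$ a sufficiently large constant, this bounds by $O(p^{d-1})$ the number of unit cubes in the ball which meet both $W$ and its complement, and lets us replace numbers of lattice points by volumes. With $s=\delta p$ it then gives, $\delta$ being arbitrary,
\[
\col(I)=\vol(\Sigma_{<j}\smallsetminus W_I)+o(p^d).
\]

\emph{End of the proof.} For $\theta\in\Sigma$ of degree one, set $\rho_I(\theta)=\min\bigl(j,\inf\{s\mid s\theta\in W_I\}\bigr)$. The last volume is $\int\rho_I^d\,d\theta$, for a measure $d\theta$ which only depends on $\Sigma$. Since $W_I+W_{I'}\subset W_{II'}$, we have $\rho_{II'}\leq\rho_I+\rho_{I'}$. The three ideals $I,I',II'$ contain $\mathfrak b$, and we conclude by the triangle inequality in $L^d$.
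\end{proof}

\subsection{The case of binary forms}
In a reduction, we denote by $T=\bigoplus_{k=0}^{2p-2}T_k$ the graded ring $R[y]/(y_1^p,y_2^p)$. Each $T_k$ is free, of rank $\min(k+1,2p-1-k)$, and $T_k=R[y]_k$ for $k<p$.

\begin{corollary}\label{cor:mink}
Let $Q\subset R[y]_k$ and $Q'\subset R[y]_l$ be submodules whose quotients are killed by $\mm^{Lp}$.
\begin{enumerate}
\item\label{cor:mink1} The product $QQ'\subset R[y]_{k+l}$ satisfies $\|QQ'\|\leq\|Q\|+\|Q'\|+o(p)$.
\item\label{cor:mink2} If $k=p-1$ and $l\leq p-1$, the image of $QQ'$ in $T_{k+l}$ satisfies the same inequality.
\end{enumerate}
\end{corollary}

\begin{proof}
We order the monomials of a given degree by the exponent of $y_1$. Let $Q(a)\subset R$ be the ideal of the coefficients of $y^a$ in those elements of $Q$ which involve no larger monomial. Then $\col(Q)=\sum_a\col(Q(a))$. In other words, $\|Q\|$ is the $L^d$-norm of $\|Q(a)\|$, where $a$ is a uniformly distributed random exponent of degree $k$. The same holds for submodules of $T_k$.

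Let us choose $\theta$ uniformly in $[0,1]$, and then a sequence of independent vectors, equal to $(1,0)$ with probability $\theta$ and to $(0,1)$ otherwise. The sum of any prescribed $i$ of these vectors is uniform among the exponents of degree $i$, because $\int_0^1\binom ie\theta^e(1-\theta)^{i-e}d\theta=1/(i+1)$.

For \eqref{cor:mink1}, let $a$ be the sum of the first $k$ vectors and $b$ that of the next $l$. Then $a$, $b$ and $a+b$ are uniform, and $Q(a)Q'(b)\subset(QQ')(a+b)$. We apply Proposition \ref{prop:mink} and take $L^d$-norms.

For \eqref{cor:mink2}, let $a$ be the sum of the first $p-1$ vectors, let $b=(b_1,b_2)$ be that of the first $l$, and set $\bar b=(b_2,b_1)$. Then $a$ and $\bar b$ are uniform, and
\[
a+\bar b=(a-b)+(l,l).
\]
Since $a-b$ is uniform of degree $p-1-l$, the exponent $a+\bar b$ is uniform among those of the monomial basis of $T_{p-1+l}$. We conclude as before, by using the ideal $Q(a)Q'(\bar b)$.
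\end{proof}

\section{Two filtrations on the Frobenius thickening}\label{sec:frob}

We work in a reduction and we set $H=S/(f_1^p,f_2^p)$. The derivations $\partial_i$ act on $H$. We denote by $\sigma\in H$ the class of $(f_1f_2)^{p-1}$.

\subsection{The filtration by adjoint ideals}
Any $m\in H$ can be written in a unique way as $m=\sum_\alpha g_\alpha^p\,z^\alpha$, with $\alpha\in\{0,\dots,p-1\}^N$ and $g_\alpha\in R$. For $g\in R$ set $\tau(g)=\sup\{t\mid g\in J_t\}$, and define
\[
w(m)=\min_\alpha\bigl(p\,\tau(g_\alpha)+|\alpha|\bigr),\qquad
U_j=\{m\in H\mid w(m)\geq(N-1)(p-1)-t_0-j\}.
\]

\begin{lemma}\label{lem:U}
The $U_j$ $(j\in\ZZ)$ form an increasing filtration of $H$ by $S$-submodules, with the following properties.
\begin{enumerate}
\item\label{lem:U1} $\mm U_j\subset U_{j-1}$, $\partial_iU_j\subset U_{j+1}$ and $(U_{j-1}:z_1)=U_j$.
\item\label{lem:U2} $\sigma\in U_0$.
\item\label{lem:U3} If $j=\kappa p+O(1)$, then $\col(U_j)\geq p^Np_g-O(p^{N-1})$.
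\end{enumerate}
\end{lemma}

\begin{proof}
\eqref{lem:U1} Multiplication by $z_i$ either raises $\alpha_i$ by one, or replaces $\alpha_i=p-1$ by $0$ and $g_\alpha$ by $z_ig_\alpha$. By \eqref{eq:J} it raises $w$ at least by one, and exactly by one if $i=1$. Since $\partial_i$ kills $p$-th powers, it lowers $w$ at most by one.

\eqref{lem:U2} Through the generator $\omega$, the Cartier operator on forms of top degree sends $g$ to the coefficient of index $(p-1,\dots,p-1)$ of $g\sigma$ (Fedder's formula, cf.\ \cite{Fed83}). On $Y$, it sends $\omega_Y(-ptD)$ to $\omega_Y(-tD)$, hence it sends $J_t$ to $J_{\lfloor t/p\rfloor}$. The coefficient $g_\alpha$ of $\sigma$ is the image of $\prod_iz_i^{p-1-\alpha_i}$, which belongs to $J_{N(p-1)-|\alpha|-t_0}$. Therefore $p\,\tau(g_\alpha)\geq(N-1)(p-1)-|\alpha|-t_0$.

\eqref{lem:U3} We have $\col(U_j)=\sum_\alpha\col(J_{t(\alpha)})$, where
\[
t(\alpha)=\bigl\lceil\bigl((N-1)(p-1)-t_0-j-|\alpha|\bigr)/p\bigr\rceil .
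\]
The integer $|\alpha|$ has mean $N(p-1)/2$ and is equidistributed modulo $p$. Since $\kappa=(N-1)/2$, the mean of $t(\alpha)$ is $(\kappa(p-1)-t_0-j)/p=O(1/p)$. By convexity, $\col(J_t)\geq p_g+t\dim(J_0/J_1)$ for all $t$, hence the assertion.
\end{proof}

\subsection{The filtration by the order of the pole}
For $0\leq k\leq2p-2$, let us set $P_k=(f_1,f_2)^{2p-2-k}H$, and let $P_{-1}=0$. Since $f_1,f_2$ is a regular sequence, we can identify $\bigoplus P_k/P_{k-1}$ with $T$ by
\[
y^a\longmapsto(-1)^{|a|}\,a_1!\,a_2!\,f_1^{p-1-a_1}f_2^{p-1-a_2}.
\]
Then $\sigma$ corresponds to $1$, and $\partial_i:P_k\to P_{k+1}$ induces multiplication by $\xi_i$. We denote by $V_{k,j}\subset T_k$ the image of $P_k\cap U_j$. We have
\begin{equation}\label{eq:sumV}
\dim P_K/(P_K\cap U_j)=\sum_{k\leq K}\col(V_{k,j}).
\end{equation}
By Lemma \ref{lem:U}, $M\cdot V_{k,j}\subset V_{k+1,j+1}$, and $V_{k,j}$ contains the image of $M^k$ if $j\geq k$. In the latter case, $\|V_{k,j}\|=O(p)$.

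\begin{proposition}\label{prop:transfer}
If $k\leq p-1$, $k\leq s\leq2p-2$ and $j\geq k$, then
\[
\|V_{s,\,j+s-k}\|\leq\|V_{k,j}\|+(s-k)\,v_n^{1/n}+o(p).
\]
\end{proposition}

\begin{proof}
By Lemma \ref{lem:BR}, $\|M^l\|=l\,v_n^{1/n}+o(p)$ for $l\leq p$. If $s\leq p-1$ we apply Corollary \ref{cor:mink}\eqref{cor:mink1} to $V_{k,j}$ and $M^{s-k}$. Otherwise we first reach the degree $p-1$ in this way, and we then apply Corollary \ref{cor:mink}\eqref{cor:mink2} with $Q'=M^{s-p+1}$.
\end{proof}

\section{Poles of order less than $p$}\label{sec:log}

\subsection{A logarithmic lattice}\label{subsec:lattice}
We first work over $\CC$. Let $B\to\Aff^N$ be the blow-up of the origin, with exceptional divisor $E$, and let $\iota:B\smallsetminus E\hookrightarrow B$ be the inclusion. The vector fields on $B$ tangent to $E$ form the sheaf $\bigoplus_i\cO_B(-E)\,\partial_i$. Let $\cN$ be the restriction to $B\smallsetminus E$ of the local cohomology module $H^2_{(f_1,f_2)}(S)$. It is a regular holonomic $D$-module, generated by the class $\sigma$ of $1/f_1f_2$, and its characteristic variety is the conormal bundle of $X\smallsetminus\{0\}$. We set
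\[
F_k=\sum_{|\beta|\leq k}\cO_B(-|\beta|E)\,\partial^\beta\sigma\subset\iota_*\cN,\qquad
\cG_k=(F_k/F_{k-1})(kE).
\]
Then $\cG=\bigoplus\cG_k$ is a quotient of $\cO_B[\zeta_1,\dots,\zeta_N]$, where $\zeta_i$ is the symbol of $\partial_i$. We regard it as a coherent sheaf on $B\times\Aff^N$. Away from $E$ it is $\cO_X[y]$, where $y^a$ stands for $(-1)^{|a|}a_1!\,a_2!\,f_1^{-a_1-1}f_2^{-a_2-1}$ and $\zeta_i$ acts as $\xi_i$.

The union of the $F_k$ is a lattice in $\iota_*\cN$, that is, a coherent module over the logarithmic differential operators which agrees with $\cN$ away from $E$, and $F_\bullet$ is a good filtration. We use the following theorem of Ginzburg (\cite[App.\,A]{Gin89}, cf.\ also \cite{WZ21}): \emph{the characteristic variety of a lattice of a regular holonomic module $\cN$ is the closure of that of $\cN$ in the logarithmic cotangent bundle.} Consequently, the part of the support of $\cG$ which lies over $E$ has dimension at most $N-1=n+1$.

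Let $B'$ be the strict transform of $\{z_1=0\}$, and set $\cG'=\cG\otimes\cO_{B'}$. The formulas above also define $F_k$, $\cG$ and $\cG'$ over $A$. In characteristic $p$, these symbols denote the reductions of the sheaves so obtained.

\begin{lemma}\label{lem:G}
The following properties hold for almost all reductions.
\begin{enumerate}
\item\label{lem:G1} For all $k$ and $t$, multiplication by $z_1$ gives an exact sequence
\[
0\longrightarrow\cG_k((t+1)E)\longrightarrow\cG_k(tE)\longrightarrow\cG'_k(tE)\longrightarrow0 .
\]
\item\label{lem:G2} $\dim H^1(B,\cG_k)=O((k+1)^n)$.
\item\label{lem:G3} The cokernel of $S[\zeta]_k\to H^0(B,\cG'_k)$ and the spaces $H^0_E(B,\cG'_k(tE))$, for $t\geq0$, have dimension $O((k+1)^{n-1})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let us first argue over $\CC$. The linear forms are sections which generate $\cO_B(-E)$. The general section $z_1$ is thus a nonzerodivisor on $\cG$, hence \eqref{lem:G1}, and the part of the support of $\cG'$ over $E$ has dimension at most $n$. Let $\cT\subset\cG'$ be the subsheaf of sections supported over $E$. The general section $z_2$ embeds $\cT((t+1)E)$ into $\cT(tE)$, so $\dim H^0_E(B,\cG'_k(tE))\leq\dim H^0(B,\cT_k)$ for $t\geq0$.

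The graded $S[\zeta]$-modules $H^1(B,\cG)$, $\operatorname{coker}(S[\zeta]\to H^0(B,\cG'))$ and $H^0(B,\cT)$ are finitely generated, because $B\to\Aff^N$ is proper. They are supported over the origin, so their dimensions are at most $n+1$, $n$ and $n$ respectively. This bounds their Hilbert functions as required.

Only finitely many coherent sheaves on $B\times\Aff^N$ occur here. By generic freeness, we can assume that these sheaves, their cohomology modules, the restriction of $\cG'/\cT$ to $E$ and the cokernels of the maps considered are all flat over $A$. Then the injections, the description of $\cT$ and the three Hilbert functions persist in the reductions.
\end{proof}

For $t\geq0$, let us set, in a reduction,
\[
\eta_k(t)=\dim H^1_E(B,\cG_k(tE)).
\]

\begin{proposition}\label{prop:compare}
For $j\geq p-1$ we have $\sum_{k<p}\col(V_{k,j})\leq\sum_{k<p}\eta_k(j-k)$.
\end{proposition}

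\begin{proof}
Since $\cG$ is flat over $A$, the reduced sheaf $\cF=F_{p-1}(jE)$ has a filtration with quotients $\cG_k((j-k)E)$, for $k<p$. The right-hand side is therefore at least $\dim H^1_E(B,\cF)$.

Away from $E$, the functions $f_1,f_2$ are part of a system of local coordinates along $X$. As $(p-1)!$ is invertible, $\cF$ is there the sheaf of all poles generated by the $f_1^{-a_1-1}f_2^{-a_2-1}$ with $|a|<p$. Multiplication by $(f_1f_2)^p$ identifies it with the sheaf associated with $P_{p-1}\subset H$, in a way compatible with the elements $\partial^\beta\sigma$. We thus obtain a map
\[
P_{p-1}\longrightarrow H^0(B\smallsetminus E,\cF)\longrightarrow H^1_E(B,\cF),
\]
and by \eqref{eq:sumV} it is enough to show that its kernel is contained in $U_j$.

An element $m$ of the kernel extends to a section of $\cF$. In the chart where $E=\{z_1=0\}$, we can write $m=\sum_\beta g_\beta z_1^{|\beta|-j}\partial^\beta\sigma$, where the $g_\beta$ are polynomials in $z_1,z_2/z_1,\dots,z_N/z_1$. For $i\gg0$ we have $z_1^ig_\beta\in\mm^i$, and
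\[
z_1^{i+j}m=\sum_\beta(z_1^ig_\beta)\,z_1^{|\beta|}\partial^\beta\sigma\in U_{-i},
\]
according to Lemma \ref{lem:U}. The same lemma allows us to cancel $z_1^{i+j}$, so $m\in U_j$.
\end{proof}

\subsection{Restriction to a hyperplane}
We set $d=n-1$ and we fix $L\geq1$. Let $Q_{k,t}\subset R'[y]_k$ be the submodule of elements which extend from $B\smallsetminus E$ to sections of $\cG'_k(tE)$. For $t\geq0$ we have
\[
M^kR'\subset Q_{k,t},\qquad M^l\,Q_{k,t}\subset Q_{k+l,t},\qquad z_2^t\,Q_{k,t}\subset Q_{k,0}.
\]

\begin{lemma}\label{lem:Q}
For $0\leq k<p$ and $0\leq t\leq Lp$, we have
\[
\col(Q_{k,t})\geq\frac{v_d}{d!}\,k\,(k-\eps t)_+^d-o(p^{d+1}).
\]
\end{lemma}

\begin{proof}
Let $K=O(p)$. By Lemma \ref{lem:G}\eqref{lem:G3}, $Q_{K,0}/M^KR'$ has dimension $O(p^d)$. Using Lemma \ref{lem:BR}, we find
\begin{align*}
\col(Q_{K,t})&\geq\col(Q_{K,0}:z_2^t)=\col(Q_{K,0})-\col\bigl(Q_{K,0}+z_2^tR'[y]_K\bigr)\\
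&\geq\col(M^KR')-t\col(M^KR^{(d-1)})-O(p^d)\\
&=\frac{v_d}{d!}\,K^d\,(K-d\eps t)-O(p^d).
\end{align*}
If $d=1$, this is the assertion. If $d\geq2$, let us take $K=k+l$ with $l=L'p$, where $L'$ is a large fixed integer. Corollary \ref{cor:mink}\eqref{cor:mink1} for the ring $R'$ gives
\begin{align*}
\|Q_{k,t}\|&\geq\|Q_{K,t}\|-\|M^lR'\|-o(p)\\
&\geq v_d^{1/d}\bigl(K(1-d\eps t/K)^{1/d}-l\bigr)-o(p).
\end{align*}
Given $\delta>0$, we can choose $L'$ such that $K(1-d\eps t/K)^{1/d}\geq K-\eps t-\delta p$ for all $t\leq Lp$. Hence $\|Q_{k,t}\|\geq v_d^{1/d}(k-\eps t)-o(p)$, as wanted.
\end{proof}

\begin{proposition}\label{prop:eta}
For $0\leq k<p$ and $0\leq s\leq Lp$, we have
\[
n!\,\eta_k(s)\leq v_n\,k^{n+1}-h_{n-1}\,k\int_0^s(k-\eps t)_+^{n-1}dt+o(p^{n+1}).
\]
\end{proposition}

\begin{proof}
Since $R$ has depth at least two at the origin, $H^0(B\smallsetminus E,\cG_k)=R[y]_k$. The image of $H^0(B,\cG_k)$ in this module contains $M^k$. Therefore, by Lemmas \ref{lem:BR} and \ref{lem:G}\eqref{lem:G2},
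\[
\eta_k(0)\leq\col(M^k)+\dim H^1(B,\cG_k)\leq v_nk^{n+1}/n!+O(p^n).
\]
Lemma \ref{lem:G}\eqref{lem:G1} yields the exact sequence
\[
H^0_E(\cG'_k(tE))\longrightarrow H^1_E(\cG_k((t+1)E))\longrightarrow H^1_E(\cG_k(tE))\longrightarrow H^1_E(\cG'_k(tE)).
\]
As $R[y]_k\to R'[y]_k$ is onto, the image of the last map contains that of $R'[y]_k$ by the connecting homomorphism, which is $R'[y]_k/Q_{k,t}$. By Lemma \ref{lem:G}\eqref{lem:G3}, it follows that
\[
\eta_k(t+1)\leq\eta_k(t)-\col(Q_{k,t})+O(p^{n-1}).
\]
We sum over $0\leq t<s$ and apply Lemma \ref{lem:Q}, recalling that $h_{n-1}=nv_{n-1}$.
\end{proof}

\begin{corollary}\label{cor:sections}
We have $\eps\leq1$ and $2\mu^{(n-2)}\geq h_{n-2}$.
\end{corollary}

\begin{proof}
Let us take $k=p-1$ and $s=\lceil k/\eps\rceil$ in Proposition \ref{prop:eta}. Since $\eta_k(s)\geq0$, we obtain $v_n\geq v_{n-1}/\eps$, that is, $v_nv_{n-2}\geq v_{n-1}^2$. The same applies to each linear section of dimension at least two, so the sequence $v_0,\dots,v_n$ is log-convex. As $v_1\geq v_0$, it is nondecreasing and convex. In particular, $\eps\leq1$.

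Let us set $\delta_j=\mu^{(j)}-\mu^{(j-1)}$. Then $\delta_0=h_0-2$ and $\delta_1=h_1-2h_0+2$ are nonnegative by Lemma \ref{lem:BR}, and for $j\geq2$,
\[
\delta_j-\delta_{j-2}=h_j-2h_{j-1}+h_{j-2}=j\,(v_j-2v_{j-1}+v_{j-2})+(v_j-v_{j-2})\geq0 .
\]
Hence $2\mu^{(n-2)}-h_{n-2}=\delta_{n-2}\geq0$.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

We now assume that $n\geq3$, so that $\kappa\geq2$. We set
\[
a_n=\frac1{n+2}\int_1^22\lambda^n\,d\lambda=\frac{2^{n+2}-2}{(n+1)(n+2)},
\qquad\text{so that}\quad C_{n,2}=\frac{(n+1)!}{a_n}.
\]

\subsection{Proof of Theorem \ref{th:refined}}
Let us fix a reduction and set $j=\lceil\kappa p\rceil+1$. We consider the uniformly bounded step functions
\[
\Phi(s)=\frac1p\,\|V_{\lfloor sp\rfloor,\,j}\|\quad(0\leq s<2),\qquad
\varphi_c(u)=\frac1p\,\|V_{\lfloor up\rfloor,\lfloor cp\rfloor}\|\quad(0\leq u<1\leq c\leq\kappa),
\]
where we agree that $\Phi(s)=0$ if $\lfloor sp\rfloor=2p-1$. By Propositions \ref{prop:compare} and \ref{prop:eta},
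\begin{equation}\label{eq:small}
\int_0^1u\,\varphi_c(u)^n\,du\leq\frac{v_n}{n+2}-h_{n-1}\gamma(c)+o(1),
\end{equation}
uniformly in $c$. On the other hand, Lemma \ref{lem:U}\eqref{lem:U3} and \eqref{eq:sumV} give
\[
n!\,p_g\leq\int_0^2\min(s,2-s)\,\Phi(s)^n\,ds+o(1).
\]
Since $\min(s,2-s)=\int_{\max(1,s)}^22s\lambda^{-2}d\lambda$, the change of variable $s=\lambda u$ transforms this into
\begin{equation}\label{eq:mixture}
n!\,p_g\leq\int_1^22\int_0^1u\,\Phi(\lambda u)^n\,du\,d\lambda+o(1).
\end{equation}
For $\lambda\in[1,2]$, let us set $c=\kappa+1-\lambda\in[1,\kappa]$. Then $\lfloor cp\rfloor+\lfloor\lambda up\rfloor-\lfloor up\rfloor\leq j$ for all $u\in[0,1)$, so Proposition \ref{prop:transfer} implies
\[
\Phi(\lambda u)\leq\varphi_c(u)+(\lambda-1)\,u\,v_n^{1/n}+o(1).
\]
By convexity of the $n$-th power,
\[
\Phi(\lambda u)^n\leq\lambda^{n-1}\bigl(\varphi_c(u)^n+(\lambda-1)\,u^nv_n\bigr)+o(1).
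\]
We insert this in \eqref{eq:mixture} and use \eqref{eq:small}. The terms other than $o(1)$ no longer depend on the reduction, and we conclude that
\begin{equation}\label{eq:refined}
n!\,p_g\leq\int_1^22\lambda^{n-1}\Bigl(\frac{\lambda\,v_n}{n+2}-h_{n-1}\gamma(\kappa+1-\lambda)\Bigr)d\lambda
=\frac{a_n\,h_n}{n+1}-h_{n-1}G_n(\eps).
\end{equation}
This is the desired inequality.\qed

\subsection{An elementary estimate}

\begin{lemma}\label{lem:numerical}
For $n\geq3$ and $0<\eps\leq1$, we have
\[
G_n(\eps)>\frac{a_n}{n+1}\Bigl(1-\frac{n-1}{2n}\,\eps\Bigr).
\]
\end{lemma}

\begin{proof}
For $b>0$, let us consider the decreasing function
\[
\psi_b(\eps)=n\int_0^b(1-\eps t)_+^{n-1}dt=\frac{1-(1-b\eps)_+^n}{\eps}.
\]
If $c\geq1+b$, then $c-u\geq bu$ on $[0,1]$, hence $\gamma(c)\geq\psi_b(\eps)/(n(n+2))$. If $0<b\leq\kappa-2$, it is therefore enough to prove that
\begin{equation}\label{eq:psi}
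\psi_b(\eps)>\beta_n\Bigl(1-\frac{n-1}{2n}\,\eps\Bigr),\qquad
\beta_n:=\frac{n^2}{(n+1)^2}\cdot\frac{2^{n+1}-1}{2^n-1}.
\end{equation}

\emph{The case $n\geq5$.} We take $b=1$ and we set $q=1-2^{-n}$. Since $q^2\geq n/(n+1)$, we have $\beta_n<2qn/(n+1)$. If $\eps\leq1/2$, then $\psi_1(\eps)\geq\psi_1(1/2)=2q>\beta_n$. If $1/2\leq\eps\leq1$, then $\psi_1(\eps)\geq q/\eps$, and \eqref{eq:psi} follows from
\[
\frac1\eps-\frac{2n}{n+1}\Bigl(1-\frac{n-1}{2n}\,\eps\Bigr)=\frac{(1-\eps)\bigl(n+1-(n-1)\eps\bigr)}{(n+1)\,\eps}\geq0 .
\]

\emph{The case $n=4$.} We take $b=1/2$. We have $\beta_4=496/375<4/3$, and
\[
\psi_{1/2}(\eps)-\frac43\Bigl(1-\frac{3\eps}8\Bigr)=\frac23-\eps+\frac{\eps^2}2-\frac{\eps^3}{16}\geq\frac23-\frac12-\frac1{16}>0 .
\]

\emph{The case $n=3$.} We have to show that $G_3(\eps)>(3-\eps)/8$. By its definition, $G_3$ is convex. Setting $c=3-\lambda$ and integrating with respect to $t$, we find
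\[
G_3(\eps)=\frac1{3\eps}\Bigl(\frac{14}{15}-\int_1^22\lambda^2\int_0^1u\,\bigl(u-\eps(c-u)\bigr)_+^3\,du\,d\lambda\Bigr).
\]
Since $\int_0^1u\,(2u-c)_+^3\,du\leq(\lambda-1)^4/8$, the double integral is at most $71/420$ when $\eps=1$. Hence $G_3(1)\geq107/420>1/4$. Moreover,
\[
G_3'(1)=-G_3(1)+\int_1^22\lambda^2\int_0^1u\,(c-u)\,(2u-c)_+^2\,du\,d\lambda .
\]
Here $\lambda^2u(c-u)\leq(\lambda c)^2/4\leq81/64$ and $\int_0^1(2u-c)_+^2\,du=(\lambda-1)^3/6$, so the double integral is at most $81/768<1/8$. Thus $G_3'(1)<-1/8$, and by convexity
\[
G_3(\eps)\geq G_3(1)-(1-\eps)\,G_3'(1)>\frac14+\frac{1-\eps}8=\frac{3-\eps}8.\qedhere
\]
\end{proof}

\subsection{End of the proof of Theorem \ref{th:main}}
By Corollary \ref{cor:sections} we have $\eps\leq1$, so Lemma \ref{lem:numerical} applies. By the same corollary,
\[
h_{n-1}\Bigl(1-\frac{n-1}{2n}\,\eps\Bigr)=h_{n-1}-\frac{h_{n-2}}2\geq h_{n-1}-\mu^{(n-2)}=\mu^{(n-1)}.
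\]
We then deduce from \eqref{eq:refined} that
\[
n!\,p_g<\frac{a_n}{n+1}\bigl(h_n-\mu^{(n-1)}\bigr)=\frac{a_n}{n+1}\,\mu,
\]
that is, $C_{n,2}\,p_g<\mu$.\qed

\subsection{Open question}\label{subsec:open}
In codimension $r$, the poles on the Frobenius thickening have orders up to $r(p-1)$, while the comparison of Proposition \ref{prop:compare} is still limited to orders less than $p$. A transfer like that of Proposition \ref{prop:transfer} then loses a factor which grows with $r$. For $r=2$ this loss is just absorbed by Lemma \ref{lem:numerical}. We do not know whether an estimate like \eqref{eq:small} holds directly for the poles of higher order, and this is what prevents us from treating the case $r\geq3$.

\begin{thebibliography}{LYZ26}

\bibitem[BR64]{BR64} D.\,A.~Buchsbaum and D.\,S.~Rim, \emph{A generalized Koszul complex. II. Depth and multiplicity}, Trans. Amer. Math. Soc. \textbf{111} (1964), 197--224.

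\bibitem[Cut14]{Cut14} S.\,D.~Cutkosky, \emph{Asymptotic multiplicities of graded families of ideals and linear series}, Adv. Math. \textbf{264} (2014), 55--113.

\bibitem[Dur78]{Dur78} A.\,H.~Durfee, \emph{The signature of smoothings of complex surface singularities}, Math. Ann. \textbf{232} (1978), 85--98.

\bibitem[Fed83]{Fed83} R.~Fedder, \emph{$F$-purity and rational singularity}, Trans. Amer. Math. Soc. \textbf{278} (1983), 461--480.

\bibitem[Gaf96]{Gaf96} T.~Gaffney, \emph{Multiplicities and equisingularity of ICIS germs}, Invent. Math. \textbf{123} (1996), 209--220.

\bibitem[Gin89]{Gin89} V.~Ginzburg, \emph{Admissible modules on a symmetric space}, Ast\'erisque \textbf{173--174} (1989), 199--255.

\bibitem[HR74]{HR74} M.~Hochster and J.\,L.~Roberts, \emph{Rings of invariants of reductive groups acting on regular rings are Cohen--Macaulay}, Adv. Math. \textbf{13} (1974), 115--175.

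\bibitem[Izu85]{Izu85} S.~Izumi, \emph{A measure of integrity for local analytic algebras}, Publ. Res. Inst. Math. Sci. \textbf{21} (1985), 719--735.

\bibitem[KK12]{KK12} K.~Kaveh and A.\,G.~Khovanskii, \emph{Newton--Okounkov bodies, semigroups of integral points, graded algebras and intersection theory}, Ann. of Math. (2) \textbf{176} (2012), 925--978.

\bibitem[KK14]{KK14} K.~Kaveh and A.\,G.~Khovanskii, \emph{Convex bodies and multiplicities of ideals}, Proc. Steklov Inst. Math. \textbf{286} (2014), 268--284.

\bibitem[KN12]{KN12} D.~Kerner and A.~N\'emethi, \emph{A counterexample to Durfee's conjecture}, C. R. Math. Acad. Sci. Soc. R. Can. \textbf{34} (2012).

\bibitem[KN13]{KN13} D.~Kerner and A.~N\'emethi, \emph{The `corrected Durfee's inequality' for homogeneous complete intersections}, Math. Z. \textbf{274} (2013); arXiv:1111.1411.

\bibitem[KN17]{KN17} D.~Kerner and A.~N\'emethi, \emph{Durfee-type bound for some non-degenerate complete intersection singularities}, Math. Z. \textbf{285} (2017).

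\bibitem[LYZ26]{LYZ26} Z.~Liu, S.\,S.-T.~Yau and M.~Zhang, \emph{The generalized Yau geometric conjecture in higher dimensions}, arXiv:2612.21717.

\bibitem[Loo84]{Loo84} E.\,J.\,N.~Looijenga, \emph{Isolated singular points on complete intersections}, London Math. Soc. Lecture Note Ser., vol.~77, Cambridge University Press, 1984.

\bibitem[MR14]{MR14} E.~Milman and L.~Rotem, \emph{Complemented Brunn--Minkowski inequalities and isoperimetry for homogeneous and non-homogeneous measures}, Adv. Math. \textbf{262} (2014), 867--908.

\bibitem[Sai83]{Sai83} K.~Saito, \emph{The zeroes of characteristic function $\chi_f$ for the exponents of a hypersurface isolated singular point}, Adv. Stud. Pure Math. \textbf{1} (1983), 195--217.

\bibitem[WZ21]{WZ21} L.~Wu and P.~Zhou, \emph{Log $D$-modules and index theorems}, Forum Math. Sigma \textbf{9} (2021), e3.

\bibitem[YZ06]{YZ06} S.\,S.-T.~Yau and L.~Zhang, \emph{An upper estimate of integral points in real simplices with an application to singularity theory}, Math. Res. Lett. \textbf{13} (2006), 911--921.

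\end{thebibliography}

\end{document}
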